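\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Avg}{\mathop{\mathbb{E}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bA}{\mathbf{A}}

\title{Vanishing of cohomology below the rank with coefficients in Banach spaces of nontrivial type for groups acting on buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

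\begin{abstract}
We prove that a simple algebraic group of rank $n\geq 2$ over any non-archimedean local field has no cohomology in degrees $1,\dots,n-1$ with coefficients in representations of small exponential growth on Banach spaces of nontrivial type. The same holds for cocompact lattices, which settles the non-archimedean case of a conjecture of Bader and Sauer. For general BN-pairs of large thickness, we remove two hypotheses from Oppenheim's vanishing theorem.
\end{abstract}

\section{Introduction}

Fixed point properties for affine actions on Banach spaces are statements about the vanishing of first cohomology. For a group acting on an $n$-dimensional affine building, one expects such vanishing to persist in all positive degrees below $n$. For unitary coefficients this is known. It was proved by Garland \cite{Gar} for large residue fields and by Casselman \cite{Cas} in general; see also \cite{BW,GRO}. Dymara and Januszkiewicz \cite{DJ} treated BN-pairs of arbitrary type and large thickness.

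Oppenheim \cite{Op1} extended the theorem of Dymara and Januszkiewicz to Banach spaces. His theorem concerns a BN-pair group whose building has compact $l$-dimensional links, and gives vanishing in degrees $1,\dots,l$ under four hypotheses. The space must be a controlled deformation of a Hilbert space, the thickness must be large in terms of this deformation, the representation must grow slowly, and its dual must be continuous. A later version of Garland's method \cite{Op2} applies to uniformly curved spaces, again for large thickness.

For Banach coefficients without a thickness assumption, two results are closest to ours. Lafforgue \cite{Laf} and Liao \cite{Li2} proved strong Banach property (T) for higher rank simple groups over non-archimedean local fields. This covers all spaces of nontrivial type, but only degree one. Recently Bader, Bader, Bader and Sauer \cite{BBBS} proved vanishing in all degrees below the rank for isometric representations on $L^p$-spaces, $1\le p<\infty$, without invariant vectors, over local fields of characteristic zero. Bader and Sauer conjectured that the same holds for all superreflexive spaces \cite[Conjecture 7]{BS}.

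The aim of this paper is to prove vanishing in all positive degrees below the rank for the full class of representations considered by Lafforgue.

The proof has an analytic part and an algebraic part. The technical heart is the analytic part. It shows that the powers of the Iwahori--Hecke operator of a dominant translation converge in norm, even if the translation is singular. The estimates of \cite{Laf} (see \cite[\S4]{Li1}) require one of the two vectors in a matrix coefficient to be fixed by a maximal compact subgroup, and this is not enough here. Our basic estimate, Lemma \ref{heis}, is a form of Lafforgue's fast Fourier transform lemma. Its proof through a product of averaging operators, and the idea of moving around a root system by means of Heisenberg groups, follow Oppenheim \cite{Op3} and de Laat and de la Salle \cite{LS}.

The algebraic part shows that a module over the Hecke algebra has no cohomology below the rank once $n$ specific operators on it are invertible. It uses a Hecke algebra form of the resolutions by induced representations in \cite[Chapter X]{BW}; compare \cite{Kat}. Killing cohomology with the centre of a Levi subgroup is also an idea of \cite{BW}, and \cite{BBBS} likewise reduces to Levi subgroups. What matters for us is that this part needs no admissibility and no topology.

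\subsection{Classes of Banach spaces}

Banach spaces are complex; real ones are handled by complexification. For $1<p\le2$ and $\tau\geq1$, let $\cE(p,\tau)$ be the class of spaces $X$ such that
\[
\Big(\Avg_{\epsilon_i=\pm1}\Big\|\sum_i\epsilon_iv_i\Big\|^2\Big)^{1/2}\le \tau\Big(\sum_i\|v_i\|^p\Big)^{1/p}
\]
for all finite families $(v_i)$ in $X$. A space has \emph{nontrivial type} if it lies in one of these classes.

For buildings that are not affine we use a different condition. Given a finite generalized polygon, consider the operators on functions on its chambers that average over panels of the first type, over panels of the second type, and over all chambers. Call them $A_1$, $A_2$ and $A$. A class $\cE$ satisfies \emph{condition} (P) if
\[
\sup_{X\in\cE}\ \max_{\{i,j\}=\{1,2\}}\|(A_iA_j-A)\otimes id_X\|_{\ell^2(X)\to\ell^2(X)}\longrightarrow0
\]
as the smallest size of a panel tends to infinity. The classes in the main theorem of \cite{Op1} satisfy (P), by the estimates of \cite[\S2.1 and \S2.4]{Op1}.

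\subsection{The main theorems}

Representations are strongly continuous, and cohomology is continuous cohomology. For a compactly generated group $G$ with a fixed word length $\ell$, let $\cF(\cE,G,s_0)$ be the class of representations $\pi$ on spaces in $\cE$ such that
\[
\sup_{g\in G}e^{-s_0\ell(g)}\|\pi(g)\|<\infty .
\]

\begin{theorem}\label{main}
Let $F$ be a non-archimedean local field of any characteristic. Let $\bG$ be a connected, simply connected, almost $F$-simple group of $F$-rank $n\geq2$, and let $G=\bG(F)$. For all $p,\tau$ there is $s_0>0$ such that every $\pi\in\cF(\cE(p,\tau),G,s_0)$ satisfies
\[
H^j(G,\pi)=0,\qquad j=1,\dots,n-1 .
\]
Moreover, $H^n(G,\pi)$ is Hausdorff, and each class in it is represented by a unique harmonic equivariant $n$-cochain on the Bruhat--Tits building.
\end{theorem}

Here an $n$-cochain is harmonic if its sum over the coherently oriented chambers of each panel is zero.

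\begin{corollary}\label{lattices}
Let $\bG$ be as above but not necessarily simply connected. Let $\Gamma$ be $\bG(F)$ or a cocompact lattice in it. For all $p,\tau$ there is $s_0>0$ such that $H^j(\Gamma,\pi)=0$ for $1\le j\le n-1$ and all $\pi\in\cF(\cE(p,\tau),\Gamma,s_0)$.
\end{corollary}

In characteristic zero every lattice in $\bG(F)$ is cocompact. Since superreflexive spaces have nontrivial type, the corollary proves \cite[Conjecture 7]{BS} for non-archimedean fields.

Our second theorem covers all the groups of \cite{Op1}, including complete Kac--Moody groups. It contains the main theorem of that paper. The dual representation need not be continuous, and the bound $D$ is arbitrary rather than close to $1$. The notation is recalled in Section \ref{bn}.

\begin{theorem}\label{general}
Let $1\le l<n$, let $D\geq1$, and let $\cE$ satisfy \textup{(P)}. There is $Q$ with the following property. Let $G$ be a locally compact group with a BN-pair of rank $n+1$ such that $B$ is compact and open, all $q_i\geq Q$, and $W_J$ is finite whenever $|J|\le l+1$. Let $\pi$ be a representation of $G$ on a space in $\cE$ with $\|\pi(g)\|\le D$ for $g\in P_J$, $|J|=2$. Then $H^j(G,\pi)=0$ for $j=1,\dots,l$.
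\end{theorem}

\subsection{Examples and sharpness}

Theorem \ref{main} applies to every uniformly bounded representation on a uniformly convex space, and also to the nonreflexive spaces of nontrivial type of \cite{PX}. It is valid for the smallest residue fields, for instance for $\mathrm{SL}_{n+1}(\mathbb F_2((t)))$. Taking $X=L^p(G)$ with $1<p<\infty$ shows that the $\ell^p$-cohomology of the building vanishes in degrees $1,\dots,n-1$ in every characteristic.

\begin{remark}
The hypotheses of Theorem \ref{main} cannot be dropped. Let $B$ be an Iwahori subgroup, and let $X$ be either $\ell^1(G/B)$ or $\ell^2(G/B)$ with weight $R^{\ell(g)}$ for a large $R$. Summation is then a continuous invariant functional on $X$, and $X^G=0$. By the long exact sequence, the kernel of this functional has nonzero $H^1$. The second example shows that the growth must be small, even on Hilbert spaces. The first, due to Lafforgue, shows that the theorem fails for every class that is closed under finite representability and contains a space of trivial type. Finally, $H^n(G,\ell^2(G/B))\neq0$ because the Steinberg representation is square integrable.
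\end{remark}

Archimedean fields, and non-cocompact lattices in positive characteristic, are not treated here. For buildings that are not affine we do not reach all spaces of nontrivial type.

\medskip
\textbf{Structure of this paper.} Section 2 fixes notation and states the results that we quote. Section 3 contains the analytic part of the argument. Section 4 contains the algebraic part and the proofs of the results above.

\section{Background}

\subsection{BN-pairs and Hecke algebras}\label{bn}

Let $G$ be a locally compact group with a BN-pair in which $B$ is compact and open. Its Weyl group $W$ is generated by $r_i$, $i\in I=\{0,\dots,n\}$. A subset $J\subseteq I$ is \emph{spherical} if $W_J=\langle r_i:i\in J\rangle$ is finite, and then $P_J=BW_JB$ is compact. Put $q_w=|BwB/B|$ and $q_i=q_{r_i}$. For a compact subgroup $K$, let $e_K$ be its Haar probability measure. We abbreviate $e_{P_J}$ to $e_J$ and $e_{\{i\}}$ to $e_i$.

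The Hecke algebra $\cH$ consists of the compactly supported $B$-bi-invariant measures on $G$. The uniform probability measures $T_w$ on the sets $BwB$ form a basis. If the lengths of $w$ and $w'$ add, then $T_wT_{w'}=T_{ww'}$ and $q_wq_{w'}=q_{ww'}$. Also
\begin{equation}\label{eJ}
(T_{r_i}-1)(T_{r_i}+q_i^{-1})=0,\qquad e_J=\frac{\sum_{w\in W_J}q_wT_w}{\sum_{w\in W_J}q_w}.
\end{equation}
There are two distinguished one-dimensional modules: the trivial module $\C$, with $T_w\mapsto1$, and the Steinberg module $\St$, with $T_{r_i}\mapsto-q_i^{-1}$. If $\pi$ is a representation on $X$, then $M=X^B$ is an $\cH$-module and $e_JM=X^{P_J}$.

\begin{lemma}[{\cite[X.1.12]{BW}}]\label{cochains}
If a locally compact group $G$ acts properly and cocompactly on a contractible, locally finite simplicial complex, then $H^*(G,\pi)$ is the cohomology of the complex of $G$-equivariant $X$-valued cochains.
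\end{lemma}

\subsection{Type and the Fourier transform}

From now on $F$ is a non-archimedean local field with residue field of order $q$. For $j\in\mathbb Z$ put $F_j=\{t\in F:|t|\le q^j\}$. We fix $\cE=\cE(p,\tau)$.

By a theorem of Bourgain \cite{Bou} (see \cite[\S2]{Li1} for this form), there are $C,\alpha>0$ such that
\[
\Big(\Avg_{u\in Z}\Big\|\Avg_{\psi\in\widehat Z}\overline{\psi(u)}v_\psi\Big\|^2\Big)^{1/2}\le C|Z|^{-\alpha}\Big(\Avg_{\psi\in\widehat Z}\|v_\psi\|^2\Big)^{1/2}
\]
for all finite abelian groups $Z$, all $X\in\cE$ and all $v_\psi\in X$. Fix $h\geq1$ with $Cq^{-h\alpha}\le\frac12$. Then every $X\in\cE$ satisfies
\begin{equation}\label{fourier}
\Avg_{u\in Z}\Big\|\Avg_{\psi\in\widehat Z}\overline{\psi(u)}v_\psi\Big\|^2\le\frac14\Avg_{\psi\in\widehat Z}\|v_\psi\|^2\qquad\text{whenever }|Z|=q^h .
\end{equation}
This is the only property of $X$ used in the proof of Theorem \ref{main}.

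\subsection{Root subgroups}

Let $G=\bG(F)$ be as in Theorem \ref{main}. Let $\bA$ be a maximal $F$-split torus and $\Phi$ its root system, which is irreducible of rank $n$. The groups of $F$-points of the relative root groups generate $G$ \cite[I.1.5.4 and I.2.3.1]{Mar}.

By \cite[Theorem 7.2]{BT}, $\bG$ contains a split semisimple $F$-subgroup with maximal torus $\bA$ and root system $\Phi'=\{\beta\in\Phi:2\beta\notin\Phi\}$. For $\beta\in\Phi'$, let $U_\beta\cong F$ be the corresponding root subgroup of this split group. These subgroups satisfy the Chevalley commutator relations. The group $\langle U_\beta,U_{-\beta}\rangle$ contains an element that normalizes $\bA$ and induces the reflection in $\beta$. The split subgroup is used for a similar purpose in \cite{Li2}.

Fix an embedding $\bG\subseteq\mathrm{SL}_N$, and let $\|g\|$ be the largest absolute value of an entry of $g$. Put
\[
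|g|=\log_q\max(\|g\|,\|g^{-1}\|),\qquad K(m)=\{g\in G:\|g-1\|\le q^{-m}\}\quad(m\geq1).
\]
The function $|\cdot|$ is subadditive, and the $K(m)$ form a basis of compact open subgroups. If $v$ is fixed by $K(m)$, then $\pi(g)v$ is fixed by $K(m+2|g|)$.

We say that $\pi$ has \emph{growth} $s$ if $\sup_gq^{-s|g|}\|\pi(g)\|<\infty$. By the Cartan decomposition, $\ell(g)$ is bounded by a constant times $1+|g|$. So for each $s>0$ there is $s_0>0$ such that all members of $\cF(\cE,G,s_0)$ have growth $s$.

A parametrization $x:F\to U_\beta$ and its inverse are polynomial maps. Hence there is an integer $L\geq1$ such that for all $m\geq1$,
\begin{equation}\label{sizes}
t\in F_m\Rightarrow|x(t)|\le Lm,\qquad |x(t)|\le m\Rightarrow t\in F_{Lm},\qquad x(F_{-Lm})\subseteq K(m).
\end{equation}
Only finitely many parametrizations will occur, and we use one $L$ for all of them.

\subsection{The affine Hecke algebra}\label{affine}

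The group $G$ has a BN-pair of irreducible affine type, in which $B$ is an Iwahori subgroup \cite{Ti}. Its building $\Sigma$ is contractible, locally finite and $n$-dimensional. Number the generators so that $W=W_{I_0}\ltimes\Lambda$, where $I_0=\{1,\dots,n\}$ and $\Lambda$ is the lattice of translations. The group $\bA(F)$ maps onto a subgroup of finite index in $\Lambda$.

We use the following parts of the Bernstein presentation \cite[\S3]{Lus}. They are not affected by our normalization of $T_w$. There is a homomorphism $\lambda\mapsto\theta_\lambda$ from $\Lambda$ to $\cH^\times$ with $\theta_\lambda=T_\lambda$ for dominant $\lambda$. If $\Theta$ is the span of its image, then:
\begin{enumerate}
\item[(H1)] the elements $T_w\theta_\lambda$, with $w\in W_{I_0}$ and $\lambda\in\Lambda$, form a basis of $\cH$;
\item[(H2)] $\Theta T_{r_i}\subseteq T_{r_i}\Theta+\Theta$ for $i\in I_0$;
\item[(H3)] $\theta_\lambda$ commutes with $T_{r_i}$ if $i\in I_0$ and $r_i$ fixes $\lambda$.
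\end{enumerate}
For $i\in I_0$, choose a nonzero dominant $\lambda_i$ that is fixed by all $r_j$ with $j\in I_0\setminus\{i\}$. After passing to a multiple, it is the image of some $a_i\in\bA(F)$. Put $\theta_i=\theta_{\lambda_i}$. Then $\theta_i^k=T_{k\lambda_i}$ acts on $X^B$ as $\pi(e_B)\pi(a_i^k)$ for $k\geq0$.

\section{Averaging operators and decay at Iwahori level}

Throughout this section, $a\in\bA(F)$ is an element that generates an unbounded subgroup. For a representation $\pi$, put
\[
\Psi_k=\pi(e_B)\pi(a^k),\qquad k\geq0 .
\]
The operators $\Psi_k$ are eventually right invariant under each element that $a$ contracts. We show that, up to an exponentially small error, this invariance spreads to the whole group.

\begin{theorem}\label{decay}
There are $s,\varepsilon>0$ such that for every representation $\pi$ of growth $s$ on a space in $\cE$, every $g\in G$ and every compact open subgroup $K$,
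\begin{equation}\label{decayineq}
\sup_{k\geq0}\ q^{\varepsilon k}\,\|\Psi_k(\pi(g)-1)\pi(e_K)\|<\infty .
\end{equation}
\end{theorem}

We begin with an estimate for Heisenberg groups. In the next lemmas, either $d=1$, or $d=2$ and $F$ has characteristic $2$. In both cases $tu^d$ is additive in $t$ and in $u$. If $x$ is a representation of an open subgroup of $F$ containing $F_i$, we write $\bar x_i$ for the average of $x(t)$ over $t\in F_i$.

\begin{lemma}\label{heis}
Let $E$ be a Banach space satisfying \eqref{fourier}. Let $x,y,z$ be representations of $F_i$, $F_j$, $F_{i+dj}$ on $E$ such that $z$ commutes with $x$ and $y$, and
\[
y(u)x(t)=x(t)y(u)z(tu^d).
\]
Suppose that all operators in the group they generate have norm at most $D$. Then for $c\le i+dj$,
\[
\|\bar x_i\bar y_j(1-\bar z_c)\|\le C_0D^2\,2^{-(i+dj-c)/(dh)},
\]
where $C_0$ depends only on $q$ and $h$.
\end{lemma}

\begin{proof}
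The operators $x(t)y(u)z(t')$ form a representation of a compact group $R$. The norm $(\int_R\|gv\|^2dg)^{1/2}$ is $R$-invariant, and it satisfies \eqref{fourier} by Fubini's theorem. Passing to it changes operator norms by a factor of at most $D^2$. So we may assume that $R$ acts isometrically.

By strong continuity, $1-\bar z_c=\sum_{b<c}(\bar z_b-\bar z_{b+1})$ in the strong operator topology. It therefore suffices to prove, for $b<c$, that
\begin{equation}\label{onescale}
\|\bar x_i\bar y_j(\bar z_b-\bar z_{b+1})\|\le q^{dh}2^{-k},\qquad k=\Big\lfloor\frac{i+dj-b}{dh}\Big\rfloor .
\end{equation}
This is clear if $k=0$, so assume $k\geq1$. Consider the characters $\chi$ of $F_{b+dh}$ that are trivial on $F_b$ and nontrivial on $F_{b+1}$. There are at most $q^{dh}$ of them. The operator $\bar z_b-\bar z_{b+1}$ is the sum of the contractive projections onto the corresponding eigenspaces $E_\chi$ of $z$. Each $E_\chi$ is $R$-invariant, and we must show that $\|\bar x_i\bar y_j\|\le2^{-k}$ on $E_\chi$.

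For $0\le\nu\le k$, put $j_\nu=j-(k-\nu)h$ and $i_\nu=b-dj_\nu$. The $j_\nu$ increase to $j_k=j$, the $i_\nu$ decrease, and $i_0\le i$. Since $i_\nu+dj_\nu=b$, the operators $\bar x_{i_\nu}$ and $\bar y_{j_\nu}$ commute on $E_\chi$. Thus
\[
(\bar x_{i_0}\bar y_{j_\nu})(\bar x_{i_\nu}\bar y_{j_{\nu+1}})=\bar x_{i_0}\bar y_{j_{\nu+1}}
\]
on $E_\chi$, and by induction
\[
\bar x_i\bar y_j=\bar x_i\,(\bar x_{i_0}\bar y_{j_1})(\bar x_{i_1}\bar y_{j_2})\cdots(\bar x_{i_{k-1}}\bar y_{j_k}).
\]
We show that each bracket has norm at most $\frac12$ on $E_\chi$.

Consider the pairing $\chi(tu^d)$ on $F_{i_\nu}\times F_{j_{\nu+1}}$. An element $u$ pairs trivially with every $t$ if and only if $u^dF_{i_\nu}\subseteq F_b$, that is, if and only if $u\in F_{j_\nu}$. Hence every character $\psi$ of $Z=F_{j_{\nu+1}}/F_{j_\nu}$ has the form $\psi(u)=\chi(t_\psi u^d)$ for some $t_\psi\in F_{i_\nu}$. Note that $|Z|=q^h$.

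Let $v\in E_\chi$ be fixed by $y(F_{j_{\nu+1}})$. The commutation relation gives
\[
\bar x_{i_\nu}\,y(u)\,x(t_\psi)v=\psi(u)\,\bar x_{i_\nu}v .
\]
Letting $u$ run over representatives of $Z$, we obtain
\[
\bar x_{i_\nu}v=\Avg_{u}\ \bar x_{i_\nu}\,y(u)\Big(\Avg_{\psi}\overline{\psi(u)}\,x(t_\psi)v\Big).
\]
By \eqref{fourier}, the right side has norm at most $\frac12\|v\|$. This proves \eqref{onescale}.
\end{proof}

\begin{definition}
A subgroup $U\le G$ is \emph{absorbed} if there are $\mu\geq1$ and $s,\varepsilon>0$ with the following property. For every representation $\pi$ of growth $s$ on a space $X\in\cE$, there is $C$ such that
\begin{equation}\label{absorbed}
\|\Psi_k(\pi(g)-1)v\|\le Cq^{-\varepsilon k}\|v\|
\end{equation}
for all integers $1\le m\le k/\mu$, all $g\in U$ with $|g|\le m$, and all $v\in X^{K(m)}$.
\end{definition}

The property persists if $\mu$ is increased or if $s$ or $\varepsilon$ is decreased. Let $\omega$ be the linear form on the real span of $\Phi$ given by $\omega(\beta)=-\log_q|\beta(a)|$. It is nonzero, because $a$ generates an unbounded subgroup.

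\begin{lemma}\label{start}
If $\beta\in\Phi'$ and $\omega(\beta)>0$, then $U_\beta$ is absorbed.
\end{lemma}

\begin{proof}
Choose $m_0$ with $K(m_0)\subseteq B$. Let $g=x(t)\in U_\beta$ with $|g|\le m$, and let $k\geq L(m_0+1)m$. By \eqref{sizes},
\[
a^kga^{-k}=x(\beta(a)^kt)\in x(F_{Lm-k})\subseteq K(m_0)\subseteq B .
\]
Hence $\Psi_k\pi(g)=\Psi_k$.
\end{proof}

\begin{lemma}\label{step}
Let $x,y,z$ parametrize three of the groups $U_\beta$. Let $V$ be trivial, or a fourth such group that commutes with the other three. Suppose that $z$ commutes with $y$, and that modulo $V$ we have
\[
z(t')x(t)=x(t)z(t'),\qquad y(u)x(t)=x(t)y(u)z(tu^d).
\]
If $x(F)$ and $V$ are absorbed, then so is $z(F)$.
\end{lemma}

\begin{proof}
Choose $\mu,s,\varepsilon$ that work for both $x(F)$ and $V$; we shall decrease $s$ at the end. The constants $L_1,L_2$ below depend only on $G$. The letter $C$ denotes constants that may depend on $\pi$, but not on $k,m,g,v$. Bars now refer to $\pi\circ x$, $\pi\circ y$ and $\pi\circ z$.

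Let $g\in z(F)$ with $|g|\le m$, let $v\in X^{K(m)}$ be a unit vector, and put $w=(\pi(g)-1)v$. Set
\[
c=Lm,\qquad j=-Lm,\qquad i=(d+1)Lm+m,
\]
so that $i+dj-c=m$. By \eqref{sizes}, $g\in z(F_c)$ and $y(F_j)$ fixes $v$. Since $g$ commutes with $y$, it follows that
\begin{equation}\label{w}
\bar z_cw=0,\qquad\bar y_jw=w .
\end{equation}

The $V$-components of the commutation relations are polynomials in the parameters. So by \eqref{sizes} there is a compact subgroup $V_m\le V$ such that
\[
R=x(F_i)\,y(F_j)\,z(F_{i+dj})\,V_m
\]
is a group, the relations hold in $R$ modulo $V_m$, and $|g'|\le L_1m$ for all $g'\in R$. The projection $P=\pi(e_{V_m})$ commutes with $\pi(R)$. Each of the vectors $w$, $\bar x_iw$ and $Pw$ is a difference of two averages of $R$-translates of $v$. These vectors therefore have norm at most $Cq^{sL_1m}$, and they are fixed by $K(L_2m)$, where $L_2=2L_1+1$.

Suppose that $k\geq\mu L_2m$. We apply \eqref{absorbed} with $L_2m$ in place of $m$, and average it over $x(F_i)$ and over $V_m$. This gives
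\[
\|\Psi_kw-\Psi_kP\bar x_iw\|\le\|\Psi_k(1-\bar x_i)w\|+\|\Psi_k(1-P)\bar x_iw\|\le Cq^{-\varepsilon k+sL_1m}.
\]
By \eqref{w}, we have $P\bar x_iw=\bar x_i\bar y_j(1-\bar z_c)Pw$. Lemma \ref{heis} applies to $E=X^{V_m}$ with $D=Cq^{sL_1m}$, and it bounds the norm of this vector by $Cq^{3sL_1m}2^{-m/(2h)}$. Since $\|\Psi_k\|\le Cq^{s|a|k}$, we conclude that
\[
\|\Psi_kw\|\le Cq^{-\varepsilon k+sL_1m}+Cq^{s|a|k+3sL_1m}\,2^{-m/(2h)} .
\]

Put $\mu'=\mu L_2$. Increasing $m$ weakens the conditions on $g$ and $v$, so we may take $m=\lfloor k/\mu'\rfloor\geq1$. Then $k/(2\mu')\le m\le k$. If $s$ is small enough in terms of $\varepsilon,\mu',L_1,|a|,h$ and $q$, both terms are at most $Cq^{-\varepsilon'k}$ for some $\varepsilon'>0$ independent of $\pi$.
\end{proof}

Let $\Phi''$ be the set of long roots of $\Phi'$ if $\Phi'$ has type $G_2$, and let $\Phi''=\Phi'$ otherwise. This is an irreducible root system of rank $n$, and its irreducible subsystems of rank two have type $A_2$ or $B_2$.

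\begin{lemma}\label{allroots}
The group $U_\beta$ is absorbed for every $\beta\in\Phi''$.
\end{lemma}

\begin{proof}
We first find $\gamma\in\Phi''$, neither orthogonal nor proportional to $\beta$, such that $\omega$ is nonzero on the plane spanned by $\beta$ and $\gamma$. If $\omega(\beta)\neq0$, this follows from irreducibility and $n\geq2$. Suppose $\omega(\beta)=0$. The span of $\{\gamma\in\Phi'':\omega(\gamma)\ne0\}$ is preserved by the reflections in these roots, and also by the reflections in the remaining roots. It is therefore the whole space, and one of these $\gamma$ is not orthogonal to $\beta$.

The roots of $\Phi''$ in this plane form a system of type $A_2$ or $B_2$. By Lemma \ref{start}, two consecutive roots in its circular order have absorbed root groups. So it suffices to prove the following. If $\beta_1,\dots,\beta_4$ are consecutive, $U_\nu=U_{\beta_\nu}$, and $U_1,U_2$ are absorbed, then $U_3$ is absorbed. We apply Lemma \ref{step} with $z(F)=U_3$ and $y(F)=U_4$, which commute. Nonzero structure constants are removed by rescaling $z$. There are four cases.
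\begin{enumerate}
\item Type $A_2$. Here $\beta_3=\beta_2+\beta_4$, the structure constant is $\pm1$, and $U_3$ commutes with $U_2$. Take $x(F)=U_2$, $V=1$ and $d=1$.
\item Type $B_2$, with $\beta_1$ short. Here $\beta_3=\beta_1+\beta_4$ and $\beta_2=2\beta_1+\beta_4$. The group $U_2$ commutes with $U_1,U_3,U_4$, and $[U_1,U_3]\subseteq U_2$. The commutator of elements of $U_1$ and $U_4$ with parameters $t,u$ has $U_3$-parameter $\pm tu$. Take $x(F)=U_1$, $V=U_2$ and $d=1$.
\item Type $B_2$, with $\beta_1$ long and $\operatorname{char}F\neq2$. Here $\beta_3=\beta_2+\beta_4$, the structure constant is $\pm2$, and $U_3$ commutes with $U_2$. Take $x(F)=U_2$, $V=1$ and $d=1$.
\item Type $B_2$, with $\beta_1$ long and $\operatorname{char}F=2$. Now $U_2$ commutes with $U_1,U_3,U_4$, and $U_3$ commutes with $U_1$. We have $\beta_2=\beta_1+\beta_4$ and $\beta_3=\beta_1+2\beta_4$. The commutator of elements of $U_1$ and $U_4$ with parameters $t,u$ has $U_3$-parameter $tu^2$. Take $x(F)=U_1$, $V=U_2$ and $d=2$.\qedhere
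\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
Choose $s,\varepsilon$ that work for all $U_\beta$ with $\beta\in\Phi''$, and fix $\pi$ of growth $s$. Let $G_0$ be the set of $g\in G$ that satisfy \eqref{decayineq} for every $K$. It is a subgroup, because of the identities
\begin{align*}
\pi(gg')-1&=(\pi(g)-1)\pi(g')+(\pi(g')-1),\\
\pi(g^{-1})-1&=-(\pi(g)-1)\pi(g^{-1}),\\
\pi(g')\pi(e_K)&=\pi(e_{g'Kg'^{-1}})\pi(g').
\end{align*}
By Lemma \ref{allroots}, $G_0$ contains $U_\beta$ for all $\beta\in\Phi''$. Hence it contains representatives of the Weyl group $W''$ of $\Phi''$. It also contains the whole relative root group of each $\gamma\in\Phi$ with $\omega(\gamma)>0$. Indeed, an element $g$ of that group satisfies $a^kga^{-k}\to1$, so $\Psi_k\pi(g)=\Psi_k$ for large $k$.

The group $W''$ acts irreducibly on the span of $\Phi$. So the $W''$-orbit of any $\gamma\in\Phi$ spans this space and has sum zero. It follows that $\omega$ is positive at some point of the orbit. Thus $G_0$ contains all the relative root groups, and $G_0=G$.
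\end{proof}

\section{Vanishing of cohomology}

\subsection{Modules over the affine Hecke algebra}

We keep the notation of Section \ref{affine}. For an $\cH$-module $M$, put
\[
C^j(M)=\bigoplus_{J\subseteq I,\ |J|=n-j}e_JM,\qquad0\le j\le n .
\]
The differential is the alternating sum of the inclusions $e_JM\subseteq e_{J\setminus\{i\}}M$, and we write $H^j(M)$ for the cohomology. A chamber is a strict fundamental domain for $G$ on $\Sigma$, and its faces have stabilizers $P_J$. So Lemma \ref{cochains} gives
\[
H^j(G,\pi)=H^j(X^B).
\]
We have $H^n(M)=M/\sum_{i\in I}e_iM$. The space of harmonic $n$-cochains is
\[
M^{\St}=\bigcap_{i\in I}\Ker e_i=\Hom_{\cH}(\St,M).
\]

The module $\cH e_J$ is projective. It has a basis consisting of the elements $T_we_J$, indexed by the cosets $wW_J$. For $J\subseteq J'$, right multiplication by $e_{J'}$ sends $T_we_J$ to $T_we_{J'}$. With these maps and the usual signs, the modules $\cH e_J$ for $J\subsetneq I$ form the chain complex of the Coxeter complex of $W$, which is contractible. They therefore give a projective resolution of the trivial module. Applying $\Hom_{\cH}(-,M)$ to it yields $C^*(M)$, so
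\begin{equation}\label{ext}
H^j(M)=\Ext^j_{\cH}(\C,M).
\end{equation}

\begin{theorem}\label{algebra}
Let $M$ be any $\cH$-module on which $1-\theta_1,\dots,1-\theta_n$ act bijectively. Then $H^j(M)=0$ for $j<n$, and the natural map $M^{\St}\to H^n(M)$ is bijective.
\end{theorem}

\begin{proof}
For $J\subseteq I_0$, let $\cH_J$ be the span of the elements $T_w\theta_\lambda$ with $w\in W_J$ and $\lambda\in\Lambda$. It is a subalgebra by (H2). By (H1), $\cH$ is a free right $\cH_J$-module. A basis consists of the $T_w$, where $w$ runs over the minimal representatives of $W_{I_0}/W_J$. Put $Y_J=\cH\otimes_{\cH_J}\C$. By freeness,
\[
\Ext^*_{\cH}(Y_J,M)=\Ext^*_{\cH_J}(\C,M).
\]

Suppose that $J\neq I_0$, and choose $i\in I_0\setminus J$. By (H3), $1-\theta_i$ is central in $\cH_J$. The endomorphism of $\Ext^*_{\cH_J}(\C,M)$ induced by a central element can be computed in either variable. In the first variable it is zero, and in the second it is bijective. Hence
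\begin{equation}\label{killed}
\Ext^*_{\cH}(Y_J,M)=0\qquad\text{for }J\subsetneq I_0 .
\end{equation}

The elements $T_w\otimes1$ form a basis of $Y_J$, indexed by the cosets $wW_J$ in $W_{I_0}$. For $J\subseteq J'$, the natural module map $Y_J\to Y_{J'}$ sends $wW_J$ to $wW_{J'}$. With the usual signs, the modules $Y^j=\bigoplus_{|J|=j}Y_J$ thus form the augmented chain complex of the Coxeter complex of $W_{I_0}$. This Coxeter complex is a sphere of dimension $n-1$. We obtain an exact sequence of $\cH$-modules
\[
0\to Y\to Y^0\to Y^1\to\dots\to Y^{n-1}\to\C\to0,\qquad\dim Y=1 .
\]
By \eqref{ext}, \eqref{killed} and dimension shifting, there are isomorphisms
\[
H^j(M)\cong\Ext^{j-n}_{\cH}(Y,M),
\]
natural in $M$. In particular, $H^j(M)=0$ for $j<n$.

The module $\St$ satisfies the hypothesis of the theorem, since $\theta_i$ acts on it by $\pm q_{\lambda_i}^{-1}\neq1$. Also $H^n(\St)=\St\ne0$. Thus $\Hom_{\cH}(Y,\St)\neq0$, and $Y\cong\St$. Now apply naturality to the homomorphisms $\St\to M$. It shows that the isomorphism $\Hom_{\cH}(\St,M)\cong H^n(M)$ is a nonzero scalar multiple of the natural map.
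\end{proof}

\subsection{Algebraic groups and their lattices}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $s,\varepsilon$ so that Theorem \ref{decay} holds for each of $a_1,\dots,a_n$. Choose $s_0$ so that the members of $\cF(\cE,G,s_0)$ have growth $s$. Let $\pi$ be such a representation, and put $M=X^B$.

On $M$, the operator $T_w$ is the average of $\pi(g)$ over the finitely many cosets $gB\subseteq BwB$. So Theorem \ref{decay} with $K=B$ gives
\[
\|\theta_i^k(T_w-1)\|_{M\to M}\le C_wq^{-\varepsilon k}\qquad(w\in W,\ i\in I_0).
\]
Taking $w=\lambda_i$, we see that $\theta_i^k$ converges in operator norm to a projection $\Pi_i$. For general $w$, we get $\Pi_iT_w=\Pi_i$.

In particular $\Pi_i\Pi_j=\Pi_i$ for all $i,j$, so the projections $\Pi_i$ have a common kernel $M_0$. This kernel is a closed $\cH$-submodule, and every $T_w$ acts as the identity on $M/M_0$. On $M_0$ we have $\|\theta_i^k\|\to0$, so $1-\theta_i$ is invertible there. Theorem \ref{algebra} gives $H^j(M_0)=0$ for $j<n$.

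The complex $C^*(M/M_0)$ is the cochain complex of a simplex with constant coefficients, so $H^j(M/M_0)=0$ for $j>0$. The long exact sequence now gives
\[
H^j(G,\pi)=H^j(M)=0,\qquad1\le j\le n-1 .
\]
Since $n\geq2$, it also gives $H^n(M_0)\cong H^n(M)$.

We have $M^{\St}\subseteq M_0$, because $\Pi_1e_i=\Pi_1$ for $i\in I$. By Theorem \ref{algebra}, $M$ is therefore the algebraic direct sum of $M^{\St}$ and the space of $n$-coboundaries. The range of a bounded operator between Banach spaces is closed if it has a closed algebraic complement. So $H^n(G,\pi)$ is Hausdorff.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lattices}]
Let $G=\bG(F)$, and let $\widetilde G$ be the group of $F$-points of the simply connected cover of $\bG$. The image $G^+$ of $\widetilde G$ is closed and normal in $G$, and $G/G^+$ is compact \cite[I.2.3.1]{Mar}. If $\pi$ has small enough growth, Theorem \ref{main} applies to its pullback to $\widetilde G$. Averaging over $G/G^+$ is a chain retraction from the $G^+$-equivariant cochains on $\Sigma$ onto the $G$-equivariant ones. By Lemma \ref{cochains}, this proves the corollary for $G$.

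Now let $\Gamma$ be a cocompact lattice, with a relatively compact Borel fundamental domain $\Omega$. Let $\widehat X$ be the space of measurable maps $f:G\to X$ that satisfy $f(\gamma g)=\pi(\gamma)f(g)$ and lie in $L^2(\Omega;X)$. The group $G$ acts on it by right translation. By Minkowski's inequality, $\widehat X\in\cE(p,\tau)$.

The inclusion $\Gamma\to G$ is a quasi-isometry. So an element $\gamma\in\Gamma$ for which $\gamma\Omega$ meets $\Omega g$ has word length at most $L'(\ell(g)+1)$, where $L'$ depends only on $\Gamma$, $\Omega$ and the word lengths. Hence the representation on $\widehat X$ lies in $\cF(\cE,G,L's_0)$.

A $G$-equivariant cochain with values in $\widehat X$ takes its values in locally constant functions. Evaluation at $1\in G$ identifies such cochains with $\Gamma$-equivariant $X$-valued cochains. The result for $G$ therefore implies the result for $\Gamma$.
\end{proof}

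\subsection{General BN-pairs}

We return to the setting of Section \ref{bn}. Let $\cK$ be the complex whose simplices are the chains $J_0\subset\dots\subset J_j$ of spherical subsets of $I$, the empty set included. The group $G$ acts properly on the Davis realization of its building, which is contractible and locally finite \cite[Chapter 18]{Dav}. The complex $\cK$ is a strict fundamental domain, and the stabilizer of a chain is $P_{J_0}$. By Lemma \ref{cochains}, $H^*(G,\pi)$ is the cohomology of
\begin{equation}\label{davis}
C^j_{\cK}(M)=\bigoplus_{J_0\subset\dots\subset J_j}e_{J_0}M,\qquad M=X^B .
\end{equation}
The next lemma is the computation of \cite{DJ} in the case of commuting projections.

\begin{lemma}\label{commuting}
Suppose that all $J$ with $|J|\le l+1$ are spherical. Let $e_i$, $i\in I$, be commuting projections on a vector space $M$, and put $e_J=\prod_{i\in J}e_i$. Then the complex \eqref{davis} is exact in degrees $1,\dots,l$.
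\end{lemma}

\begin{proof}
Decomposing $M$ into joint eigenspaces, we may assume that $e_i=0$ for $i$ in some set $U$, and $e_i=1$ for $i\notin U$. Let $\cK_i$ consist of the chains with $i\in J_0$, and let $\cK^U=\bigcup_{i\in U}\cK_i$. Then \eqref{davis} computes $H^*(\cK,\cK^U;M)$. Since $\cK$ is a cone, we are done if $U$ is empty. Otherwise this group equals $\widetilde H^{*-1}(\cK^U;M)$.

The intersection $\bigcap_{i\in J}\cK_i$ is a cone if $J$ is spherical, and it is empty otherwise. By the nerve lemma, $\cK^U$ is homotopy equivalent to the complex of spherical subsets of $U$. That complex contains the $l$-skeleton of the simplex on $U$, so its reduced cohomology vanishes in degrees below $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Suppose that there are counterexamples $(G_k,\pi_k)$ with $\min_iq_i\to\infty$. By \cite{FH}, the order of $r_ir_{i'}$ is at most $8$ for all $i,i'$. After passing to a subsequence, we may assume that they all have the same Coxeter system, and that $H^j(G_k,\pi_k)\neq0$ in the same degree $j$, with $1\le j\le l$.

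Let $M_k$ be the space of $B$-fixed vectors of $\pi_k$, and let $M$ be the Banach ultraproduct of the $M_k$ along a free ultrafilter. We have $\|T_{r_i}\|\le D$ on each $M_k$. So every $T_w$, and every $e_J$ with $J$ spherical, defines an operator on $M$.

Let $J=\{i,i'\}$ with $i\ne i'$. The map $v\mapsto(\pi_k(g)v)_{gB\subseteq P_J}$ embeds $M_k$ in the space of vector-valued $\ell^2$-functions on the chambers of a generalized polygon, with distortion at most $D^2$. It carries $e_i,e_{i'},e_J$ to $A_1,A_2,A$. By (P), we get $e_ie_{i'}=e_J=e_{i'}e_i$ on $M$.

Next let $J$ be spherical, and let $w_J$ be the longest element of $W_J$. For $w\in W_J\setminus\{w_J\}$ we have $q_w/q_{w_J}\le1/\min_iq_i$. So \eqref{eJ} gives $e_J=T_{w_J}$ on $M$, and in particular $e_i=T_{r_i}$. Every $r_i$ with $i\in J$ occurs in a reduced word for $w_J$. Hence $e_J=\prod_{i\in J}e_i$ on $M$. By Lemma \ref{commuting}, the ultraproduct $C^*_{\cK}(M)$ of the complexes $C^*_{\cK}(M_k)$ is exact in degree $j$.

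On the other hand, $C^j_{\cK}(M_k)$ contains a cocycle $c_k$ of norm one such that $\|c_k-db\|\geq\frac12$ whenever $\|b\|\le k$. Otherwise successive approximation would make every cocycle a coboundary. The sequence $(c_k)$ defines a cocycle in $C^j_{\cK}(M)$ that is not a coboundary, which is a contradiction.
\end{proof}

\end{document}
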